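# Full regularity for the three-dimensional steady Hall-MHD system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1$ weak solution of the steady viscous and resistive Hall-MHD system in three dimensions is smooth when the forces are smooth. The result holds in the interior and, for both standard magnetic boundary conditions, up to the boundary. No smallness, symmetry, boundedness or local energy inequality is assumed. The best previous result for general large solutions was the partial regularity theorem of Chae and Wolf, which applies to suitable weak solutions and allows a one-dimensional singular set.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be open, let $\mu,\nu,\varepsilon>0$, and write $J=\operatorname{curl}B$. The steady Hall-MHD system is

$$-\mu\Delta u+u\cdot\nabla u+\nabla\pi=J\times B+f,\qquad \operatorname{div}u=0,\tag{1.1}$$

$$\operatorname{curl}(\nu J+\varepsilon J\times B-u\times B-g)=0,\qquad \operatorname{div}B=0.\tag{1.2}$$

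For $\varepsilon=0$, weak solutions in $H^1$ are smooth by a routine bootstrap. For $\varepsilon>0$, (1.2) is a quasilinear system. Its principal part is invariant under $B\mapsto B(\lambda\,\cdot)$, so the critical Sobolev space is $\dot H^{3/2}$ and the energy space is supercritical.

### Previous results

- Chae and Wolf [3] considered *suitable* weak solutions, which satisfy a local energy inequality. They proved regularity outside a closed set of Hausdorff dimension at most one.
- Chae and Wolf [4] proved full regularity for solutions depending on only two variables.
- Zeng [12] constructed $H^1$ weak solutions in bounded domains for large forces, and $H^2$ solutions for small forces.
- Zeng and Zhang [13] treated the boundary condition $B\times n=0$ with $g\in L^q$, $q>3$. They proved that $B$ is Hölder continuous *if it is bounded*, and constructed such solutions for *small* forces. They identify the lack of an $L^\infty$ bound on $B$ as the obstacle.
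- Perturbative theories in Besov-type spaces are developed in [9] and [7].

To my knowledge, full regularity in three dimensions was open even for $f=g=0$, as was the existence of smooth solutions for arbitrary smooth forces.

### New results

Let $\Gamma\subset\partial\Omega$ be relatively open, possibly empty. Assume that near each point of $\Gamma$, $\Omega$ is the region on one side of a smooth surface, with outer normal $n$. In the theorems, "loc" means locally in $\Omega\cup\Gamma$.

A divergence-free $B\in H^1_{\rm loc}$ is a *weak solution* of (1.2) if

$$\int_\Omega(\nu J+\varepsilon J\times B-u\times B-g)\cdot\operatorname{curl}\psi=0\tag{1.3}$$

for all $\psi\in C_c^\infty(\Omega)$, and one of the following conditions holds on $\Gamma$.

- **(C) Perfect conductor.** $B\cdot n=0$, and the tangential electric field vanishes. The latter means that (1.3) holds for all smooth $\psi$ with compact support in $\Omega\cup\Gamma$.
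- **(N) Normal field.** $B\times n=0$ and $u\cdot n=0$.

A weak solution of (1.1)–(1.2) has in addition $u\in H^1_{\rm loc}$ and $u=0$ on $\Gamma$, and satisfies (1.1) in distributions.

**Theorem 1.** *Let $3<q<\infty$ and $u,g\in L^q_{\rm loc}$, with $\operatorname{div}u=0$. Every weak solution of (1.2) belongs to $W^{1,q}_{\rm loc}$, hence to $C^{0,1-3/q}_{\rm loc}$. For $q=3$ there are unbounded weak solutions.*

**Theorem 2.** *Let $3<q<\infty$, let $l\ge0$ be an integer, and let $f,g\in W^{l,q}_{\rm loc}$. Every weak solution of (1.1)–(1.2) satisfies $u\in W^{l+2,q}_{\rm loc}$ and $B\in W^{l+1,q}_{\rm loc}$. In particular, if $f$ and $g$ are smooth, then $u,B\in C^\infty(\Omega\cup\Gamma)$.*

**Corollary 3.** *Let $\Omega$ be a smooth, bounded, simply connected domain with connected boundary, and let $\Gamma=\partial\Omega$. For all $f,g\in C^\infty(\overline\Omega)$, and for either boundary condition, (1.1)–(1.2) has a solution in $C^\infty(\overline\Omega)$.*

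Thus, for these forces, the singular set of [3] is empty and suitability is automatic. In smooth domains, the boundedness and smallness hypotheses in the regularity and existence theorems of [13] are unnecessary. Theorems 1 and 2 are local, so they also apply on $\mathbb R^3$ and $\mathbb T^3$.

### Method

The starting point is an idea that Danchin and Tan [5] used for the time-dependent problem with small data. One takes the *electron velocity* $v=u-\varepsilon J$ as an unknown, and tests the equations so that the Hall term cancels. In the steady case, after normalising constants, $v$ satisfies

$$v+v\times B=\nabla\phi+u-g,\qquad \operatorname{div}v=0,$$

where $\phi$ is the electric potential. The cancellation becomes the pointwise identity $v\cdot\nabla\phi=|v|^2-v\cdot(u-g)$, which does not contain $B$. The splitting into a scalar equation and a div-curl system was used for bounded $B$ in [13].

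The proof has three steps.

1. A truncation in $|B|$ shows that the cancellation can be used on level sets of $\phi$, for every weak solution.
2. This leads to $\phi\in L^\infty$ and to the critical bound $\int_{D_r}|\nabla B|^2\le Cr$ on balls of radius $r$. Averages of $B$ could still grow like $\log(1/r)$.
3. A large average field makes the equation for $\phi$ degenerate across field lines. We recover uniform estimates on thin ellipsoids aligned with that field. The oscillation of $\phi$ at scale $2^{-i}$ then decays like $\exp(-ci/\log i)$. This is summable, so $B$ is bounded.

**Notation.** $D_r(x)$ is the open ball, $D_r=D_r(0)$, and $B_{x,r}$ is the mean of $B$ over $D_r(x)$. We write $\langle m\rangle=(1+|m|^2)^{1/2}$. Suprema and oscillations of measurable functions are essential.

## 2. Reduction to a local statement

Replacing $(B,u,g)$ by $(\varepsilon B/\nu,\,u/\nu,\,\varepsilon g/\nu^2)$, we may take $\nu=\varepsilon=1$ in (1.2). Until Section 7 we assume $3<q\le6$ and set

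$$\delta=1-3/q\in(0,\tfrac12],\qquad p=6/\delta\ge12.$$

Let $U$ be a ball. Let $O$ be either $U$ or $U\cap\Omega$; in the second case we require $\overline U\cap\partial\Omega\subset\Gamma$. Consider

$$B\in H^1(U),\quad v\in L^2(U),\quad \phi\in W^{1,3/2}(U),\quad G\in L^q(U),$$

and a measurable matrix field $A$ with $|A-I|\le\frac12$ in operator norm. We assume the following.

**(H1)** We have $\operatorname{div}v=0$ in $O$, the functions $v,\phi,G$ vanish on $U\setminus O$, and

$$Av+v\times B=\nabla\phi+G\quad\text{in }U.\tag{2.1}$$

**(H2)** If $x\in O$ and $D_{3r}(x)\subset U$, then, with all balls centred at $x$,

$$\|\operatorname{curl}B\|_{L^2(D_r)}+\|\operatorname{div}B\|_{L^2(D_r)}\le\tfrac1{10}\|\nabla B\|_{L^2(D_r)}+C\|v\|_{L^2(D_{3r})}+Cr^{1/2+\delta}.$$

**Proposition 4.** *Under (H1) and (H2), $B$ is Hölder continuous on $O\cap V$ for every open $V\Subset U$.*

We first check that a weak solution as in Theorem 1 gives such data in a small ball $U$ centred at any $z\in\Omega\cup\Gamma$. Put $v=u-J$ and $G=u-g$, so that $\operatorname{div}v=0$. The field

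$$E=J+J\times B-u\times B-g\in L^{3/2}_{\rm loc}$$

is curl-free. Near $z$ we can therefore write $E=-\nabla\phi$ with $\phi\in W^{1,3/2}$. This is (2.1) in $\Omega$, with $A=I$.

**Interior points.** Take $O=U\Subset\Omega$. Then (H2) follows from $\operatorname{curl}B=u-v$ and $\|u\|_{L^2(D_r)}\le Cr^{1/2+\delta}$.

**Boundary points.** Let $\rho$ be the reflection $y+tn(y)\mapsto y-tn(y)$, $y\in\Gamma$, and let $P$ be its Jacobian matrix. On $\Gamma$ we have $P=I-2n\otimes n$. Extend $B$ to $U\setminus\Omega$ by

$$\widehat B=\pm P^{-1}(B\circ\rho),$$

with the plus sign for (C) and the minus sign for (N). The traces agree, so the extended field lies in $H^1(U)$. Its Jacobian matrix outside $\Omega$ is

$$\nabla\widehat B=\pm P^{-1}(\nabla B\circ\rho)P+O(|B\circ\rho|).$$

Since $P$ is within $C\operatorname{diam}U$ of an orthogonal matrix,

$$|\operatorname{curl}\widehat B|+|\operatorname{div}\widehat B|\le C(|u|+|v|)\circ\rho+C(\operatorname{diam}U)|\nabla\widehat B|+C|\widehat B|.\tag{2.2}$$

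For small $U$, the gradient term contributes at most the first term on the right of (H2). The terms in $u\in L^q$ and $\widehat B\in L^6$ contribute at most $Cr^{1/2+\delta}$. It remains to treat $v\circ\rho$ and to check (H1).

*Case (C).* Take $O=U\cap\Omega$ and $A=I$, and extend $v$ and $G$ by zero. By (1.3), the zero extension of $E$ is curl-free in $U$. Hence we can choose $\phi\in W^{1,3/2}(U)$ vanishing outside $O$, which gives (H1). For $x\in O$ we have $\rho(D_r(x)\setminus\Omega)\subset D_{3r}(x)$, so (2.2) gives (H2).

*Case (N).* Take $O=U$, and on $U\setminus\Omega$ define

$$\widehat\phi=\phi\circ\rho,\quad \widehat v=|\det P|\,P^{-1}(v\circ\rho),\quad \widehat G=P^T(G\circ\rho),\quad A=\frac{P^TP}{|\det P|}.$$

For small $U$ we have $|A-I|\le\frac12$. The identity $P^T(Pa\times Pb)=(\det P)\,a\times b$, together with $\det P<0$, gives (2.1) outside $\Omega$.

The boundary conditions imply $v\cdot n=0$, that is, $\int_\Omega v\cdot\nabla\zeta=0$ for all smooth $\zeta$ supported near $z$. By a change of variables, also

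$$\int_{U\setminus\Omega}\widehat v\cdot\nabla\zeta=\int_\Omega v\cdot\nabla(\zeta\circ\rho)=0\qquad(\zeta\in C_c^\infty(U)).$$

So the extension of $v$ is divergence-free in $U$, and (H1) holds. Finally $|v\circ\rho|\le C|\widehat v|$, so (2.2) gives (H2).

Sections 3–6 prove Proposition 4.

## 3. Energy inequalities on level sets

Call a pair $k\in\mathbb R$, $\eta\in C_c^\infty(U)$ *admissible* if $k\ge0$ or $\operatorname{supp}\eta\subset O$. The hypotheses are invariant under $(v,\phi,G)\mapsto-(v,\phi,G)$, so each statement below also holds for $-\phi$.

**Lemma 5.** *For admissible $k,\eta$,*

$$\int_{\{\phi>k\}}\eta^2(Av-G)\cdot v=-\int(\phi-k)_+\,v\cdot\nabla(\eta^2).\tag{3.1}$$

*Proof.* By (2.1), almost everywhere

$$v\cdot\nabla\phi=(Av-G)\cdot v\in L^1(U).$$

We cannot test $\operatorname{div}v=0$ directly with $\eta^2(\phi-k)_+$, since $\phi$ is not known to be in $H^1$. Instead put

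$$T_N=\min\{(\phi-k)_+,N\},\qquad \chi_M=\min\{1,(2-|B|/M)_+\},\qquad \zeta=\eta^2T_N\chi_M.$$

The factors are bounded Sobolev functions, so the product rule applies. Moreover,

$$\chi_M|\nabla\phi|\le(2+2M)|v|+|G|,\qquad |\nabla\chi_M|\le|\nabla B|/M.$$

Thus $\zeta\in H^1(U)$. It has compact support in $U$ and, by admissibility, vanishes outside $O$. Hence $\zeta\in H^1_0(O)$, and

$$0=\int v\cdot\nabla\zeta=\int_{\{k<\phi<k+N\}}\eta^2\chi_M(Av-G)\cdot v+\int T_N\chi_M\,v\cdot\nabla(\eta^2)+\int\eta^2T_N\,v\cdot\nabla\chi_M.$$

The last term is at most $CNM^{-1}\|v\|_2\|\nabla B\|_2$ in absolute value. Let $M\to\infty$ and then $N\to\infty$. Dominated convergence applies because $\phi\in L^3$ and $v\in L^2$. ∎

Since $Av\cdot v\ge\frac12|v|^2$, Young's inequality gives, for admissible $k,\eta$,

$$\int_{\{\phi>k\}}\eta^2|v|^2\le C\int(\phi-k)_+^2|\nabla\eta|^2+C\int_{\{\phi>k\}}\eta^2|G|^2.\tag{3.2}$$

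We also need a version adapted to a constant field $m\in\mathbb R^3$. Let $S_m$ be the symmetric matrix that fixes $m$ and acts as multiplication by $\langle m\rangle^{-1}$ on $m^\perp$. In particular $S_0=I$. Put

$$K_m=1+|B-m|\mathbf 1_O.$$

**Lemma 6.** *There is an absolute constant $C_0$ such that, for all $m$ and all admissible $k,\eta$,*

$$\int_{\{\phi>k\}}\eta^2\Big(|v|^2+\frac{|S_m\nabla\phi|^2}{K_m^2}\Big)\le C_0\int K_m^2(\phi-k)_+^2|S_m\nabla\eta|^2+C_0\int_{\{\phi>k\}}\eta^2|G|^2.\tag{3.3}$$

*Proof.* Write $S=S_m$, $K=K_m$, $\Lambda=\langle m\rangle$ and $\xi=v+v\times m$. Solving for $v$ gives

$$v=\Sigma(m)\xi:=\frac{\xi+(m\cdot\xi)m+m\times\xi}{\Lambda^2}=S^2\xi+\Lambda^{-2}m\times\xi.\tag{3.4}$$

In particular $|v|^2=v\cdot\xi=|S\xi|^2$. By (2.1), $\xi=\nabla\phi+\beta$, where

$$\beta=G+(I-A)v-v\times(B-m),\qquad|\beta|\le K|v|+|G|.$$

Set $\tilde v=v-\Lambda^{-2}m\times\nabla\phi=S^2\xi+\Lambda^{-2}m\times\beta$. Since $|S|\le1$ and $|S^{-1}|\le\Lambda$,

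$$|S\nabla\phi|\le2K|v|+|G|,\qquad|S^{-1}\tilde v|\le2K|v|+|G|.\tag{3.5}$$

The function $\Psi=\frac12(\phi-k)_+^2$ lies in $W^{1,1}$, and $m\times\nabla\Psi$ is divergence-free. Hence

$$\int(\phi-k)_+(m\times\nabla\phi)\cdot\nabla(\eta^2)=0,$$

and we may replace $v$ by $\tilde v$ on the right of (3.1). That side is therefore bounded by

$$2\int|\eta|\,(\phi-k)_+|S\nabla\eta|\,(2K|v|+|G|).$$

Young's inequality gives the estimate for $v$. The first inequality in (3.5) then gives the estimate for $S\nabla\phi$. ∎

## 4. A De Giorgi lemma

The next lemma is De Giorgi's argument [6] with an integrable ellipticity ratio, in the spirit of Trudinger [11]; see also [2]. We prove the form that we need.

**Lemma 7.** *Let $h\in W^{1,3/2}(D_1)$, $F\in L^q(D_1)$, and $K\ge1$ with $\|K\|_{L^p(D_1)}\le K_*$. Suppose that for all $k\ge0$ and $\eta\in C_c^\infty(D_1)$,*

$$\int_{\{h>k\}}\eta^2K^{-2}|\nabla h|^2\le C_0\int K^2(h-k)_+^2|\nabla\eta|^2+C_0\int_{\{h>k\}}\eta^2F^2.$$

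*(a) With $C=C(q,K_*)$,*

$$\sup_{D_{1/2}}h\le C\big(\|h_+\|_{L^3(D_{3/4})}+\|F\|_q\big).$$

*(b) If also $|\{h\le0\}\cap D_{3/4}|\ge\kappa>0$, there are $\tau\in(0,1)$ and $C$, depending only on $q,K_*,\kappa$, such that*

$$\sup_{D_{1/2}}h_+\le\tau\sup_{D_1}h_++C\|F\|_q.$$

*Proof.* Let $1/\sigma=1/2+1/p$. Take $0\le\eta\le1$ supported in $D_R$, $R\le1$, and put $a=|\{h>k\}\cap D_R|$. Hölder's inequality and the hypothesis give

$$\|\nabla(\eta(h-k)_+)\|_\sigma\le C\|\nabla\eta\|_\infty\|(h-k)_+\|_{L^3(D_R)}+C\|F\|_q\,a^{1/2-1/q}.\tag{4.1}$$

By the Sobolev and Hölder inequalities, $\|\eta(h-k)_+\|_3$ is at most $Ca^{1/6-1/p}$ times the left side of (4.1). Since $p\ge12$ and $1/3-1/q=2/p$, we get

$$\|\eta(h-k)_+\|_3\le C\|\nabla\eta\|_\infty\,a^{1/p}\|(h-k)_+\|_{L^3(D_R)}+C\|F\|_q\,a^{1/3+1/p}.\tag{4.2}$$

(a) Suppose $\|F\|_q\le1$. Put

$$k_i=1-2^{-i},\qquad R_i=\tfrac12+2^{-i-2},\qquad Y_i=\|(h-k_i)_+\|_{L^3(D_{R_i})}.$$

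Then $|\{h>k_{i+1}\}\cap D_{R_i}|\le(2^{i+1}Y_i)^3$, and (4.2) gives $Y_{i+1}\le C4^iY_i^{1+3/p}$. If $Y_0$ is below a positive constant depending on $q,K_*$, then $Y_i\to0$, so $h\le1$ in $D_{1/2}$. Homogeneity in $(h,F)$ gives (a).

(b) We may assume $0<M:=\sup_{D_1}h_+<\infty$. Let $N$ be an integer, to be fixed in terms of $q,K_*,\kappa$. If $\|F\|_q>2^{-N}M$, the claim holds with $C=2^N$.

Otherwise put $k_i=M(1-2^{-i})$ and $a_i=|\{h>k_i\}\cap D_{3/4}|$. By (4.1),

$$\|\nabla(h-k_i)_+\|_{L^\sigma(D_{3/4})}\le C2^{-i}M\qquad(i\le N).$$

The function $\min\{(h-k_i)_+,\,k_{i+1}-k_i\}$ vanishes on a subset of $D_{3/4}$ of measure at least $\kappa$. The $L^1$ Poincaré inequality therefore yields

$$2^{-i-1}Ma_{i+1}\le C\int_{\{k_i<h\le k_{i+1}\}\cap D_{3/4}}|\nabla h|\le C2^{-i}M(a_i-a_{i+1})^{1/\sigma'},$$

where $\sigma'=\sigma/(\sigma-1)$. Thus $a_{i+1}^{\sigma'}\le C(a_i-a_{i+1})$, and summing gives $Na_N^{\sigma'}\le C$. Applying (a) to $h-k_N$, we obtain

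$$\sup_{D_{1/2}}h\le k_N+C2^{-N}Ma_N^{1/3}+C\|F\|_q.$$

Fix $N$ so large that $Ca_N^{1/3}\le\frac12$, and take $\tau=1-2^{-N-1}$. ∎

## 5. The potential is bounded

From now on, centres of balls lie in $O\cap V$ for an arbitrary fixed $V\Subset U$, and radii are sufficiently small. Constants may depend on $V$ and on the data of Proposition 4, but never on the centre or the radius. When an earlier estimate is needed at nearby centres, we apply it with a slightly larger $V$.

Define the scale-invariant quantities

$$e(x,r)=\Big(\frac1r\int_{D_r(x)}|\nabla B|^2\Big)^{1/2},\qquad j(x,r)=\Big(\frac1r\int_{D_r(x)}|v|^2\Big)^{1/2}.$$

By Poincaré's inequality,

$$|B_{y,s}-B_{x,r}|\le Ce(x,r)\quad\text{if }D_s(y)\subset D_r(x)\text{ and }s\ge r/4.\tag{5.1}$$

Hence, at Lebesgue points,

$$|B(x)-B_{x,r}|\le C\sum_{i\ge0}e(x,2^{-i}r).\tag{5.2}$$

**Lemma 8.** *We have*

$$e(x,r/2)\le\tfrac23e(x,r)+Cj(x,3r)+Cr^\delta,\tag{5.3}$$

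$$j(x,r)\le C\Big(r^{-3}\int_{D_{2r}(x)}\phi^2\Big)^{1/2}+Cr^\delta,\tag{5.4}$$

$$j(x,r)\le C\operatorname*{osc}_{D_{2r}(x)}\phi+Cr^\delta.\tag{5.5}$$

*Proof.* Let $H$ be harmonic in $D_r(x)$ with $B-H\in H^1_0$. With integrals over $D_r(x)$,

$$\int|\nabla(B-H)|^2=\int\nabla B:\nabla(B-H)=\int\operatorname{curl}B\cdot\operatorname{curl}(B-H)+\int\operatorname{div}B\,\operatorname{div}(B-H).$$

So $\|\nabla(B-H)\|_2\le\|\operatorname{curl}B\|_2+\|\operatorname{div}B\|_2$. Since $|\nabla H|^2$ is subharmonic and $H$ minimises the Dirichlet integral,

$$\int_{D_{r/2}(x)}|\nabla H|^2\le\frac18\int_{D_r(x)}|\nabla B|^2.$$

Now (H2) gives (5.3), because $\frac12+\frac{\sqrt2}{10}<\frac23$.

Inequality (3.2) for $\pm\phi$ with $k=0$ gives (5.4), since $\int_{D_{2r}(x)}|G|^2\le Cr^{1+2\delta}$. If $D_{2r}(x)\subset O$, all levels are admissible, so any constant may be subtracted from $\phi$ in (5.4). Otherwise $\phi$ vanishes on a subset of $D_{2r}(x)$ of positive measure, so $|\phi|\le\operatorname{osc}\phi$ in that ball. In both cases (5.5) follows. ∎

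**Lemma 9.** $\phi\in L^\infty_{\rm loc}(U)$.

*Proof.* **Step 1: if $\phi\in L^t_{\rm loc}(U)$ with $2<t<\infty$, then $B\mathbf 1_O\in L^s_{\rm loc}(U)$ for $2\le s<t$.**

Let $r_i=2^{-i}r_0$ with $r_0$ small. By (5.4), Jensen's inequality and Fubini's theorem, the functions $j(\cdot,3r_i)$ are bounded in $L^t(O\cap V)$ uniformly in $i$. By (5.3), so are the functions $e(\cdot,r_i)$.

Fubini's theorem also gives $\|e(\cdot,r_i)\|_{L^2(O\cap V)}\le Cr_i\|\nabla B\|_2$. By interpolation, $\sum_i\|e(\cdot,r_i)\|_{L^s(O\cap V)}<\infty$. The claim follows from (5.2).

**Step 2: if $\phi\in L^t_{\rm loc}(U)$ and $B\mathbf 1_O\in L^s_{\rm loc}(U)$ with $2<s,t<\infty$, then $\phi\in L^{t_1}_{\rm loc}(U)$ for**

$$t_1=\frac{\min\{t/2,\ 1+t(1/2-1/q)\}}{1/6+1/s}.\tag{5.6}$$

Let $\gamma=\min\{t-2,\ t(1-2/q)\}>0$. Multiply (3.2) for $\pm\phi$ by $\gamma k^{\gamma-1}$ and integrate over $k>0$. This gives

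$$\int\eta^2|\phi|^\gamma|v|^2\le C\int|\phi|^{\gamma+2}|\nabla\eta|^2+C\int\eta^2|\phi|^\gamma|G|^2<\infty.$$

Since $|\nabla\phi|\le(2+|B|\mathbf 1_O)|v|+|G|$, we get $|\phi|^{\gamma/2}\nabla\phi\in L^\sigma_{\rm loc}$, where now $1/\sigma=1/2+1/s$. Also $|\phi|^{1+\gamma/2}\in L^2_{\rm loc}$. Truncating and passing to the limit shows that $|\phi|^{1+\gamma/2}\in W^{1,\sigma}_{\rm loc}$. Sobolev embedding gives (5.6).

**Step 3: conclusion.** Let $T=\sup\{t:\phi\in L^t_{\rm loc}(U)\}\ge3$, and suppose $T<\infty$. By Step 1 and $B\in L^6$, we may let $t\uparrow T$ and $s\uparrow T^*:=\max\{6,T\}$ in (5.6). Since $t_1\le T$, this gives

$$\min\Big\{\frac T2,\ 1+T\Big(\frac12-\frac1q\Big)\Big\}\le T\Big(\frac16+\frac1{T^*}\Big)\le\min\Big\{\frac T3,\ 1+\frac T6\Big\}.$$

This is impossible for $q>3$. So $T=\infty$, and Step 1 gives $K_0\in L^p_{\rm loc}(U)$. By Lemma 6 with $m=0$, we can apply Lemma 7(a) to $\pm\phi$, rescaled from any ball compactly contained in $U$. ∎

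Lemmas 8 and 9 give the critical bound

$$e(x,r)\le C.\tag{5.7}$$

Applying (5.1) along dyadic chains of balls, we deduce

$$|B_{x,r}-B_{y,s}|\le C\Big(1+\log\frac Rr+\log\frac Rs\Big)\quad\text{if }r,\ s,\ |x-y|\le R,\tag{5.8}$$

$$\langle B_{x,r}\rangle\le C\log(1/r).\tag{5.9}$$

We also have an estimate of John–Nirenberg type:

$$\int_{O\cap D_r(x)}|B-B_{x,r}|^p\le Cr^3.\tag{5.10}$$

Indeed, by (5.2) and (5.8), $|B(y)-B_{x,r}|\le C+C\sum_ie(y,2^{-i}r)$ for almost every $y\in O\cap D_r(x)$. By (5.7) and Fubini's theorem,

$$\int_{O\cap D_r(x)}e(y,2^{-i}r)^p\,dy\le C\int_{D_r(x)}e(y,2^{-i}r)^2\,dy\le C4^{-i}r^2\int_{D_{2r}(x)}|\nabla B|^2\le C4^{-i}r^3.$$

Minkowski's inequality now gives (5.10).

## 6. Field-aligned ellipsoids

For $m\in\mathbb R^3$ and $\Lambda=\langle m\rangle$, consider the ellipsoid $\mathcal E=x+RS_mD_1$. It satisfies

$$D_{R/\Lambda}(x)\subset\mathcal E\subset D_R(x),\qquad|\mathcal E|=|D_1|R^3\Lambda^{-2}.$$

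Put

$$\mathcal K(x,R,m)=\Big(\frac1{|\mathcal E|}\int_{\mathcal E}K_m^p\Big)^{1/p}.$$

Choose a maximal $R/\Lambda$-separated set $\{y_i\}$ in $\mathcal E\cap O$. The balls $D_{R/\Lambda}(y_i)$ cover $\mathcal E\cap O$. The balls of half that radius are disjoint and lie in $x+2RS_mD_1$, so the covering balls have total volume at most $64|\mathcal E|$. Summing (5.10) over them gives, with $C$ independent of $m$,

$$\mathcal K(x,R,m)\le C+C\sup_{y\in O\cap D_R(x)}|B_{y,R/\Lambda}-m|.\tag{6.1}$$

For $m=B_{x,R}$, (5.8) bounds this by $C(1+\log\Lambda)$. The next lemma removes the logarithm by showing that a large mean field forces the scaled energy to be small.

**Lemma 10.** $\mathcal K(x,r,B_{x,r})\le C$.

*Proof.* Put $m=B_{x,r}$, $\Lambda=\langle m\rangle$ and $L=1+\log\Lambda$. By (5.9), for any fixed $a,b>0$,

$$\Lambda^ar^b\to0\quad\text{as }r\to0,\text{ uniformly in }x.\tag{6.2}$$

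In particular, all radii used below are small. Fix $y\in O\cap D_r(x)$.

*The electron velocity is small.* Let $r/\Lambda\le s\le3\Lambda r$, and put $R=2\Lambda s\le6\Lambda^2r$. For $y'\in O\cap D_R(y)$, (5.8) with outer radius $7\Lambda^2r$ gives $|B_{y',2s}-m|\le CL$. By (6.1), $\mathcal K(y,R,m)\le CL$.

Fix $\eta_0\in C_c^\infty(D_1)$ with $\eta_0=1$ on $D_{1/2}$, and set $\eta(z)=\eta_0(S_m^{-1}(z-y)/R)$. Then $\eta=1$ on $D_s(y)$ and $|S_m\nabla\eta|\le C/R$. Apply (3.3) to $\pm\phi$ with $k=0$. Since $\phi$ is bounded,

$$\int_{D_s(y)}|v|^2\le CR^{-2}\cdot R^3\Lambda^{-2}\cdot L^2+CR^{1+2\delta}.$$

Dividing by $s=R/(2\Lambda)$ and using (6.2), we obtain

$$j(y,s)^2\le CL^2\Lambda^{-1}+C\Lambda(\Lambda^2r)^{2\delta}\le C\Lambda^{-1/2}\qquad(r/\Lambda\le s\le3\Lambda r).\tag{6.3}$$

*The gradient of $B$ is small.* Let $r/\Lambda\le s\le r$ and $N=\lfloor\log_2\Lambda\rfloor$. Iterate (5.3) $N$ times, starting from the radius $2^Ns\le\Lambda r$. By (5.7), (6.3) and (6.2),

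$$e(y,s)\le C(2/3)^N+C\Lambda^{-1/4}+C(\Lambda r)^\delta\le C\Lambda^{-1/4}.$$

There are at most $CL$ dyadic scales between $r/\Lambda$ and $r$. Hence (5.1) and (5.8) give

$$|B_{y,r/\Lambda}-m|\le|B_{y,r/\Lambda}-B_{y,r}|+|B_{y,r}-B_{x,r}|\le CL\Lambda^{-1/4}+C\le C.$$

The lemma follows from (6.1). ∎

**Lemma 11.** *There is $\theta\in(0,1)$, independent of $x$ and $r$, such that, with $\Lambda=\langle B_{x,r}\rangle$,*

$$\operatorname*{osc}_{D_{r/(4\Lambda)}(x)}\phi\le\theta\operatorname*{osc}_{D_r(x)}\phi+Cr^{\delta/2}.\tag{6.4}$$

*Proof.* Let $m=B_{x,r}$, $S=S_m$ and $X(y)=x+rSy$. On $D_1$ define

$$h=\phi\circ X,\qquad K=K_m\circ X,\qquad F=r|G|\circ X.$$

By Lemma 10, $\|K\|_{L^p(D_1)}\le C$. By (6.2),

$$\|F\|_{L^q(D_1)}\le r^\delta\Lambda^{2/q}\|G\|_q\le Cr^{\delta/2}.$$

Since $\nabla h=r(S\nabla\phi)\circ X$, (3.3) becomes the inequality assumed in Lemma 7, for $\pm h$ and all admissible pairs. Put $\omega=\operatorname{osc}_{D_1}h$. It suffices to prove

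$$\operatorname*{osc}_{D_{1/4}}h\le\theta\omega+C\|F\|_q.\tag{6.5}$$

*Case 1: $X(D_{1/2})\subset O$.* Every level is admissible for cutoffs supported in $D_{1/2}$. Let $c$ be the midpoint of $\inf_{D_1}h$ and $\sup_{D_1}h$. Both functions $y\mapsto\pm(h(y/2)-c)$ are at most $\omega/2$, and one of them is nonpositive on at least half of $D_{3/4}$. Lemma 7(b), applied to that one, gives (6.5) with $\theta=(1+\tau)/2$.

*Case 2: otherwise.* Then $O=U\cap\Omega$, and $z_0=X(y_0)\in\Gamma$ for some $y_0\in D_{1/2}$. Let $n=n(z_0)$. Since $\Gamma$ is smooth, points $z$ near $z_0$ with $n\cdot(z-z_0)>C|z-z_0|^2$ lie outside $\Omega$. Consider the cap

$$\Big\{y\in D_{1/4}(y_0):\ (y-y_0)\cdot\frac{Sn}{|Sn|}>\frac18\Big\}\subset D_{3/4},$$

whose volume is an absolute constant. For $y$ in this cap, $|X(y)-z_0|\le r$. Using $|Sn|\ge1/\Lambda$ and (6.2), we also have

$$n\cdot(X(y)-z_0)>\frac r{8\Lambda}>Cr^2.$$

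So $h=0$ on the cap, and in particular $\omega=\sup h_++\sup(-h)_+$. Apply Lemma 7(b) to $h$ and to $-h$, and add the results. This gives (6.5). ∎

**Proof of Proposition 4.** Let $\omega_i$ be the oscillation of $\phi$ on $D_{2^{-i}}(x)$, for large $i$. This sequence is nonincreasing, and it is bounded uniformly in $x$. By (5.9), $4\langle B_{x,2^{-i}}\rangle\le C_1i$. So (6.4) gives

$$\omega_{i+\ell}\le\theta\omega_i+C2^{-i\delta/2}\qquad\text{whenever }2^\ell\ge C_1i.\tag{6.6}$$

For large $N$, take $\ell=\lceil\log_2(2C_1N)\rceil$ and iterate between the indices $N$ and $2N$. We get

$$\omega_{2N}\le C\theta^{\lfloor N/\ell\rfloor}+C2^{-N\delta/2}\le C\exp(-cN/\log N).$$

Thus $\sum_i\omega_i\le C$. By (5.3) and (5.5),

$$e(x,2^{-i-1})\le\tfrac23e(x,2^{-i})+C\omega_{i-3}+C2^{-i\delta}.\tag{6.7}$$

Hence $\sum_ie(x,2^{-i})\le C$. By (5.1), the averages $B_{x,r}$ are bounded uniformly in $x$ and $r$.

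Now (6.4) shows that the inequality in (6.6) holds with a fixed $\ell$. So $\omega_i\le C2^{-\alpha i}$ for some $\alpha>0$. After decreasing $\alpha$, (6.7) gives $e(x,r)\le Cr^\alpha$. By (5.1) and (5.2), $|B(x)-B(y)|\le C|x-y|^\alpha$ for Lebesgue points $x,y\in O\cap V$. ∎

## 7. Proofs of the main results

We use three classical facts. Each is local in $\Omega\cup\Gamma$, with $3<q<\infty$ and $i\ge0$ an integer.

- **(R1)** Let $a$ be a bounded, uniformly elliptic matrix field, not necessarily symmetric. Let $\phi\in H^1$ solve $\operatorname{div}(a\nabla\phi+F)=0$, with $\phi=0$ or $(a\nabla\phi+F)\cdot n=0$ on $\Gamma$. If $a$ is Hölder continuous and $F\in L^q$, then $\phi\in W^{1,q}$. If $a,F\in W^{i,q}$ with $i\ge1$, then $\phi\in W^{i+1,q}$. This is the standard $L^q$ theory; see [10, Ch. 3].
- **(R2)** Let $B\in H^1$ be divergence-free, with $B\cdot n=0$ or $B\times n=0$ on $\Gamma$. If $\operatorname{curl}B\in W^{i,q}$, then $B\in W^{i+1,q}$. See [1, §3], applied to cutoffs of $B$.
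- **(R3)** An $H^1$ weak solution of the steady three-dimensional Navier–Stokes equations that vanishes on $\Gamma$, with force in $W^{i,q}$, belongs to $W^{i+2,q}$. See [8, §§IV.4–5 and IX.5].

**Proof of Theorem 1.** Apply Section 2 and Proposition 4 with the exponent $\min\{q,6\}$. They show that $B$ is locally Hölder continuous in $\Omega\cup\Gamma$. By (2.1), the local potential $\phi$ is then in $H^1$. By (3.4), in $\Omega$ we have

$$v=\Sigma(B)(\nabla\phi+G),\qquad\operatorname{div}\big(\Sigma(B)(\nabla\phi+G)\big)=0.\tag{7.1}$$

On $\Gamma$, $\phi=0$ in case (C) and $v\cdot n=0$ in case (N). The matrix $\Sigma(B)$ is Hölder continuous, and $\Sigma(B)\xi\cdot\xi\ge\langle B\rangle^{-2}|\xi|^2$. By (R1), $\nabla\phi\in L^q_{\rm loc}$ for the original exponent $q$. So $J=u-v\in L^q_{\rm loc}$, and (R2) gives $B\in W^{1,q}_{\rm loc}$.

For $q=3$, fix a unit vector $\mathbf e$ and define on $D_{1/10}$

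$$b(x)=\log\log\frac1{|x|},\qquad B=\tfrac12\operatorname{curl}\big(b(x)\,\mathbf e\times x\big).$$

Then $B=b\,\mathbf e+O(1)$ is divergence-free and unbounded, and $|\nabla B|\le C/(|x|\log(1/|x|))$. Hence $(1+|B|)|\nabla B|\in L^3$. So $B\in H^1$ solves (1.2) with $u=0$ and $g=\nu J+\varepsilon J\times B\in L^3$. With $f=-J\times B\in L^3$, it solves the full system. ∎

**Proof of Theorem 2.** All spaces here are local. Since $u\in H^1\subset L^6$, Theorem 1 gives $B\in W^{1,q_0}$ with $q_0=\min\{q,6\}$. Then $J\times B+f\in L^{q_0}$, so $u$ is bounded by (R3). Applying Theorem 1 and (R3) again gives $B\in W^{1,q}$ and $u\in W^{2,q}$.

Suppose $B\in W^{i,q}$ and $u\in W^{i+1,q}$ with $1\le i\le l$. Since $q>3$, the space $W^{i,q}$ is an algebra and is stable under smooth maps. Hence $\Sigma(B)$ and $\Sigma(B)G$ lie in $W^{i,q}$. By (7.1) and (R1), $\phi\in W^{i+1,q}$, so $J\in W^{i,q}$. Then (R2) gives $B\in W^{i+1,q}$, and (R3) gives $u\in W^{i+2,q}$. Induction completes the proof. ∎

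**Proof of Corollary 3.** By Theorem 2, it suffices to find a weak solution. This follows from the usual Galerkin argument, as in [12], which we recall.

Let $W$ be the space of divergence-free $H^1$ fields with $B\cdot n=0$ in case (C), or with $B\times n=0$ in case (N). Under our assumptions on $\Omega$, $\|B\|_{H^1}\le C\|\operatorname{curl}B\|_2$ on $W$; see [1].

Consider pairs consisting of a divergence-free field in $C_c^\infty(\Omega)$ and a field in $W\cap C^\infty(\overline\Omega)$. Choose a sequence that is $C^1$-dense among such pairs, and use its finite spans as Galerkin spaces. Testing with $(u,B)$ cancels all nonlinear terms and leaves the coercive expression

$$\mu\|\nabla u\|_2^2+\nu\|J\|_2^2-\int_\Omega(f\cdot u+g\cdot J).$$

Brouwer's theorem therefore gives approximate solutions bounded in $H^1$. A subsequence converges weakly in $H^1$ and strongly in $L^4$, which suffices to pass to the limit in every term.

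Finally, each test field allowed in (1.3) differs from a smooth element of $W$ by a gradient. To see this, solve a Neumann problem in case (C) and a Dirichlet problem in case (N). So the limit is a weak solution. ∎
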